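\documentclass[a4paper, 12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[]{Stability of solitary waves in generalized Zakharov--Kuznetsov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
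We prove orbital and asymptotic stability of the solitary waves of the generalized Zakharov--Kuznetsov equation under perturbations that are small in $L^2$, for every $L^2$-subcritical power and every dimension $d\ge 2$ (with an integrability assumption on the solution if $d\ge5$). The main step excludes nonzero imaginary eigenvalues of the linearization for an arbitrary exponentially decaying potential. It combines a weighted Hardy inequality with analytic continuation and needs no numerical input.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
We study the long time behaviour, near a solitary wave, of real solutions of the generalized Zakharov--Kuznetsov equation
\begin{equation}
\label{ZK}
\partial_t u + \partial_1\left(\Delta u + f(u)\right) = 0\, ,\qquad f(u) = |u|^{p-1}u\, ,
\end{equation}
where $x = (x_1,x_\perp)\in\R\times\R^{d-1}$ and $d\ge 2$. We always assume that
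\begin{equation}
\tag{\bf A1}
p>1\, ,\qquad (d-2)\,p < d+2\, .
\end{equation}
Then $-\Delta Q + Q = Q^p$ has a unique positive radial solution $Q\in H^1(\R^d)$. It is smooth, it satisfies $|\partial^\gamma Q|\le C_\gamma Q\le C'_\gamma e^{-|x|}$ for all $\gamma$, and
$$
L := -\Delta + 1 - pQ^{p-1}\quad\text{has the kernel}\quad \spn\{\partial_1Q,\dots,\partial_dQ\}
$$
(see \cite{Kw, We, CGNT}). The solitary waves of \eqref{ZK} are the translates of $Q_c(x-cte_1)$, where $Q_c(x) = c^{1/(p-1)}Q(\sqrt c\,x)$ and $c>0$. We write $\Lambda Q_c = \partial_cQ_c$ and $\Lambda Q = \Lambda Q_1$, so that $L\Lambda Q = -Q$.

\medskip
\noindent
For the stability results we restrict ourselves to the subcritical range
\begin{equation}
\tag{\bf A2}
p < 1+\frac 4d\, .
\end{equation}
In this range $\langle\Lambda Q,Q\rangle>0$, where $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\R^d)$. Moreover, by \cite{We},
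\begin{equation}
\label{Weinstein}
\langle Lz,z\rangle\ge0\ \text{ if }z\in H^1,\ \langle z,Q\rangle=0,\ \text{ with equality only for }z\in\ker L\, .
\end{equation}

\medskip
\noindent
Orbital stability in $H^1$ under {\bf (A2)} is due to de Bouard \cite{dB}. The existing results on asymptotic stability reduce the question to a Liouville theorem for the linearized equation $\partial_tz=\partial_1Lz$ and prove the latter with a virial identity. For $d=1$, Martel \cite{Ma} found an identity that has a sign for every $p$. For $d\ge2$ the sign has had to be checked numerically. C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} obtained asymptotic stability in $H^1$ for $d=p=2$ in this way. Their sign condition holds for $d=2$ only up to $p\approx2.15$, and it fails for $d=3$, $p=2$. That case was treated by Farah, Holmer, Roudenko and Yang \cite{FHRY} with a different numerical verification, which has a counterpart for the critical case $d=2$, $p=3$ in \cite{FHRY2}. To our knowledge the rest of the subcritical range has remained open, and stability under $L^2$-perturbations has not been proved for any $d\ge2$. For the integrable Korteweg--de Vries and Benjamin--Ono equations, $L^2$-stability is proved in \cite{MV} and \cite{BKV}.

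\medskip
\noindent
We prove the linear Liouville theorem under {\bf (A1)} alone (Theorem \ref{thLiouville}). We then prove orbital and asymptotic stability in $L^2$ in the whole range {\bf (A2)} (Theorem \ref{thMain} and Corollary \ref{corMain}). The convergence that we obtain is in $L^2$ on half spaces. We do not address strong convergence in $H^1$, which \cite{CMPS, FHRY} obtain for $p=2$.

\medskip
\noindent
One step of our proof resembles the approach of Stannat \cite{St} to bistable fronts. There the perturbation is divided by a solution of the linearized equation, and the quotient is estimated by a weighted Hardy inequality. That inequality follows from a pointwise bound $-\theta'+\theta^2\ge\kappa_0$ on the logarithmic derivative $\theta$ of the weight, and the remaining neutral direction is removed by an ordinary differential equation for the phase. We use the same substitution, with the companion condition $\theta'+\theta^2\ge\kappa_0$, on each first order factor of the free part of $\partial_1L$. The resulting inequality is uniform in the position of the characteristic roots. It allows us to improve the decay of an eigenfunction step by step and finally to show that it vanishes.

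\medskip
\noindent
Several other ideas have a history. Improving decay by analytic continuation along the characteristic variety is the mechanism of the Rellich type theorems in \cite{Ho}. Proving superexponential decay and then vanishing is the strategy of \cite{FH}, and \cite{HS} identifies the exceptional decay rates of higher order elliptic operators. Such exceptional rates also occur for \eqref{ZK}. The new point is that they can be bypassed along one particular direction, which is an axis of the symmetrizing coordinates of \cite{GH}. The use of the weight $e^{ax_1}$ goes back to \cite{PW}. In Section \ref{secNonlinear} we combine Kato's identity \cite{Ka} with a linear estimate for a truncated perturbation, as in the virial--Kato method of \cite{CDM}.

\medskip
\noindent
We first fix some notation. For $\zeta=\xi+iy\in\C^d$ let
$$
\hat z(\zeta)=\int e^{-ix\cdot\zeta}z(x)\,dx\, ,\qquad P(\zeta)=\zeta_1(1+\zeta^2)\, ,\qquad\zeta^2=\zeta_1^2+\dots+\zeta_d^2\, .
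$$
Thus $\hat z(\cdot+iy)$ is the Fourier transform of $e^{y\cdot x}z$, and $iP$ is the symbol of $\partial_1(1-\Delta)$. For $\Omega\subset\R^d$ let $T(\Omega)=\R^d+i\Omega$, and let $B_r$ be the open ball of radius $r$ about $0$. Finally, put
$$
e_\pm=\left(\tfrac12,\pm\tfrac{\sqrt3}2,0,\dots,0\right)\, .
$$
The following Lemma contains all that we need to know about $P$.

\begin{lemma}
\label{lemGeometry}
Let $\omega\in\R\setminus\{0\}$ and $\Sigma=\{\zeta\in\C^d\mid P(\zeta)=\omega\}$. Then $\zeta_1\ne0$ and $\nabla P\ne0$ on $\Sigma$. Moreover:
\begin{itemize}
\item[(i)] There is $r_0>1$ such that for $0<r\le r_0$ every connected component of $\Sigma\cap T(B_r)$ contains a real point.
\item[(ii)] If $\tau>1$, every $\zeta\in\Sigma$ with $\im\zeta=\tau e_+$ is a limit of points of $\Sigma$ with imaginary parts $\tau'e_+$, $1<\tau'<\tau$.
\item[(iii)] There are $C$ and $\tau_0$ such that
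$$
\tau|\zeta_1|\le C\left(|P(\zeta)-\omega|+|e_+\cdot\nabla P(\zeta)|\right)\qquad\text{if }\im\zeta=\tau e_+\, ,\ \tau\ge\tau_0\, .
$$
\end{itemize}
\end{lemma}

\noindent
Lemma \ref{lemGeometry} is proved in Section \ref{secRigidity}. Next we state the functional inequality. For a function of one complex variable $\sigma$, we denote by $\|\cdot\|_t$ the $L^2$-norm on the line $\im\sigma=t$.

\begin{proposition}
\label{propDivision}
Let $0<\eps\le1$, $\tau\in\R$, and let $q$ be a monic cubic polynomial. Let $h$ be holomorphic in a neighbourhood of the strip $|\im\sigma-\tau|\le\eps$. Suppose that $qh=\hat F$, where $e^{\tau s}\cosh(\eps s)F(s)\in L^2(\R)$. Then
$$
\|q^{(k)}h\|_\tau\le C_\eps\left(\|qh\|_{\tau-\eps}+\|qh\|_{\tau+\eps}\right)\, ,\qquad k=0,1,2,3\, ,
$$
where $C_\eps$ depends neither on $q$ nor on $\tau$.
\end{proposition}

\noindent
We defer the proof to Section \ref{secHardy}. Together the two statements give the following spectral result, which is proved in Section \ref{secRigidity}.

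\begin{theorem}
\label{thRigidity}
Let $d\ge2$, and let $V$ be real and measurable with $|V(x)|\le Ce^{-\kappa|x|}$ for some $\kappa>0$. Let $0\le a<\min\{\kappa/2,1\}$ and $\omega\in\R\setminus\{0\}$. If $e^{ax_1}z\in L^2(\R^d)$ and
$$
\partial_1(-\Delta+1-V)z=i\omega z
$$
in the sense of distributions, then $z=0$.
\end{theorem}

\begin{example}
\label{exGround}
The potential $V=pQ^{p-1}$ satisfies the assumptions, with
$$
\kappa=\tfrac12\min\{1,p-1\}\, ,\qquad a=\kappa/8\, .
$$
This choice of $V$, $\kappa$ and $a$ is fixed until the end of Section \ref{secNonlinear}. For $|c-1|\le\frac12$, the functions $Q_c$, $\Lambda Q_c$, $V_c=pQ_c^{p-1}$ and their derivatives are $O(e^{-\kappa|x|})$.
\end{example}

\subsection{Realization of \eqref{ZK} as evolution equation}

Uniqueness in $H^1$ is not known for all $d$ and $p$. We therefore work with weak solutions and never use uniqueness.

\begin{definition}
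\label{defSolution}
A finite energy solution is a distributional solution $u\in L^\infty_{\rm loc}([0,\infty);H^1\cap L^{2p})$ of \eqref{ZK}.
\end{definition}

\noindent
Such a solution has $\partial_tu\in L^\infty_{\rm loc}([0,\infty);H^{-2})$, hence $u\in C([0,\infty);L^2)$. Since $f(u)\in L^2$, mollification in $x$ shows that $\|u(t)\|_{L^2}$ is conserved.

Under {\bf (A2)} the condition $u\in L^{2p}$ is automatic if $(d-2)p\le d$, and so for all $p$ if $d\le4$. In this case every $u(0)\in H^1$ gives rise to a finite energy solution. Indeed, a sharp Fourier truncation of \eqref{ZK} conserves mass and energy, the Gagliardo--Nirenberg inequality bounds the $H^1$-norm, and one passes to the limit by local compactness.

\medskip
\noindent
Assumption {\bf (A2)} means that $p<3$ and that $4/(3-p)$ is smaller than the Sobolev exponent of $H^1$. H\"older's inequality therefore gives
\begin{equation}
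\label{Sobolev}
\int|\eta|^{p-1}|\varphi_1||\varphi_2|\,dx\lesssim\|\eta\|_{L^2}^{p-1}\|\varphi_1\|_{H^1}\|\varphi_2\|_{H^1}\, .
\end{equation}
Here and below $\lesssim$ means $\le$ up to a constant factor.

\section{The linear case}

\noindent
Let $H^k_a=\{z\mid e^{ax_1}z\in H^k\}$ and $L^2_a=H^0_a$. On $L^2_a$ we consider
$$
\cA=\partial_1L=\cA_0+\cV\, ,\qquad\cA_0=\partial_1(1-\Delta)\, ,\qquad\cV z=-\partial_1(Vz)\, .
$$
The operator $\cA_0$ is the Fourier multiplier $iP(\xi+iae_1)$, and
\begin{equation}
\label{ImP}
\im P(\xi+ite_1)=t\left(1-t^2+3\xi_1^2+|\xi_\perp|^2\right)\, ,\qquad t\in\R\, .
\end{equation}
Hence $e^{t\cA_0}$ maps $L^2_a$ to $H^1_a$ with norm $O(t^{-1/2})$. The operator $\cV$ is bounded from $H^1_a$ to $L^2_a$ and from $L^2_a$ to $H^{-1}_a$. It follows that $\cA$, with domain $D(\cA_0)\subset H^2_a$, generates a $C_0$-semigroup.

\begin{proposition}
\label{propSpectrum}
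Assume {\bf (A1)}. The spectrum of $\cA$ in $\{\re\lambda\ge0\}$ consists of finitely many isolated eigenvalues of finite algebraic multiplicity. The only one on the imaginary axis is $0$, and $\ker\cA=\ker L$. If $\cP$ is the Riesz projection of these eigenvalues, then for some $b_0>0$
\begin{equation}
\label{Decay}
\|e^{t\cA}(1-\cP)z\|_{L^2_a}\lesssim e^{-b_0t}\|z\|_{L^2_a}\, ,\qquad t\ge0\, .
\end{equation}
\end{proposition}

\begin{proof}
Let $\re\lambda\ge-a/2$ and $\zeta=\xi+iae_1$. By \eqref{ImP},
$$
|\lambda-iP(\zeta)|\ge\tfrac a4(1+|\xi|^2)\, .
$$
So the multiplier $\zeta_1/(\lambda-iP(\zeta))$ tends to $0$ as $|\xi|\to\infty$, uniformly in $\lambda$, and its supremum tends to $0$ as $|\lambda|\to\infty$. Since $V$ vanishes at infinity, $(\lambda-\cA_0)^{-1}\cV$ is compact on $L^2_a$, and its norm is small for large $|\lambda|$. The analytic Fredholm theorem gives the first assertion, together with a uniform bound on $(\lambda-\cA)^{-1}$ for large $|\lambda|$.

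The Gearhart--Pr\"uss theorem \cite{Pr} states that a $C_0$-semigroup on a Hilbert space decays exponentially if its resolvent is bounded on the right half plane. It yields \eqref{Decay}. Nonzero imaginary eigenvalues are excluded by Theorem \ref{thRigidity}. Finally, $\partial_1$ is injective on $L^2_a$, so $\cA z=0$ implies $z=(1-\Delta)^{-1}Vz$. Since $Vz\in L^2\cap L^2_a$, we get $z\in H^2$ and $z\in\ker L$.
\end{proof}

\begin{theorem}
\label{thLiouville}
Assume {\bf (A1)}. Every bounded solution $z\in C(\R;L^2_a)$ of $\partial_tz=\partial_1Lz$ is of the form $z(t)=v\cdot\nabla Q$ with a constant vector $v$.
\end{theorem}

\begin{proof}
Letting $s\to-\infty$ in $(1-\cP)z(t)=e^{(t-s)\cA}(1-\cP)z(s)$ shows that $z=\cP z$. So $z$ is a bounded solution on $\R$ of a finite dimensional linear system whose only imaginary eigenvalue is $0$. Such a solution is constant and lies in $\ker\cA$.
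\end{proof}

\noindent
The same proof works for every smaller $a>0$. The theorem therefore applies to solutions with any uniform exponential decay in $x_1$, as considered in \cite{CMPS}. We now turn to the subcritical case and put
$$
\cN=\spn\{\Lambda Q,\partial_1Q,\dots,\partial_dQ\}\, .
$$

\begin{theorem}
\label{thLinear}
Assume {\bf (A2)}. Then the range of $\cP$ is $\cN$. If $z\in C([0,T];L^2_a)$ solves $\partial_tz=\cA z+H+\nu$ with $H\in L^2(0,T;H^{-2}_a)$ and $\nu\in L^1(0,T;\cN)$, then
\begin{equation}
\label{LinearEst}
\int_0^T\|z\|_{L^2_a}^2\,dt\lesssim\|z(0)\|^2_{L^2_a}+\int_0^T\left(\|H\|^2_{H^{-2}_a}+|\langle z,Q\rangle|^2+|\langle z,\nabla Q\rangle|^2\right)dt\, ,
\end{equation}
with a constant independent of $T$ and $\nu$.
\end{theorem}

\begin{proof}
Suppose that $\cA z=\lambda z$ with $\re\lambda>0$. Then
$$
\hat z=-\frac{i\zeta_1}{\lambda-iP}\,\widehat{Vz}\, .
$$
For $\im\zeta=te_1$, $0\le t\le a$, we have $|\lambda-iP|\ge\re\lambda$, and hence $|\zeta_1||1+\zeta^2|=|P|\lesssim|\lambda-iP|$. The multiplier is thus $O((1+|\xi|^2)^{-1})$ on this strip, and $z\in H^2$. Pairing the equation with $Q$ and with $Lz$ gives $\langle z,Q\rangle=0$ and $\re\lambda\,\langle Lz,z\rangle=0$. By \eqref{Weinstein}, $Lz=0$, and therefore $z=0$.

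\smallskip
We have $\cA\Lambda Q=-\partial_1Q$, so $\cN$ is contained in the generalized kernel. For the converse it suffices to show that $\cA z=v_0\Lambda Q+v\cdot\nabla Q$ implies $z\in\cN$. By linearity we may take $z$ real. Pairing with $Q$ gives $v_0=0$. Next we pair with
$$
\Theta(x)=\int_{-\infty}^{x_1}v_\perp\cdot\nabla_\perp Q(s,x_\perp)\,ds\, ,
$$
which lies in $H^k_{-a}$ for all $k$. Since $L\partial_1\Theta=0$ and $\langle\partial_1Q,\Theta\rangle=0$, we obtain
$$
0=\langle\partial_1\Theta,\Theta\rangle=\frac12\int\Big(v_\perp\cdot\nabla_\perp\int Q\,dx_1\Big)^2dx_\perp\, .
$$
So $v_\perp=0$ and $z+v_1\Lambda Q\in\ker\cA$. This identifies the range of $\cP$.

\smallskip
To prove \eqref{LinearEst}, let $SH(t)=\int_0^te^{(t-s)\cA_0}H(s)\,ds$. By \eqref{ImP} and Young's inequality at each frequency, $S$ is bounded from $L^2(0,T;H^k_a)$ to $L^2(0,T;H^{k+2}_a)$, uniformly in $T$. Put $z_0=SH$ and $z_1=S\cV z_0$. The norms of $z_0$, $z_1$ and $\cV z_1$ in $L^2(0,T;L^2_a)$ are bounded by the norm of $H$. The function $w=z-z_0-z_1$ solves
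$$
\partial_tw=\cA w+\cV z_1+\nu\, ,\qquad w(0)=z(0)\, .
$$
Since $(1-\cP)\nu=0$, Duhamel's formula and \eqref{Decay} bound $(1-\cP)w$, and hence $(1-\cP)z$, in $L^2(0,T;L^2_a)$. Finally, the functionals $\langle\cdot,Q\rangle$ and $\langle\cdot,\partial_jQ\rangle$ are bounded on $L^2_a$ and separate the points of $\cN$. Hence
$$
\|z\|_{L^2_a}\lesssim\|(1-\cP)z\|_{L^2_a}+|\langle z,Q\rangle|+|\langle z,\nabla Q\rangle|\, ,
$$
which completes the proof.
\end{proof}

\section{The nonlinear equation}
\label{secNonlinear}

\noindent
In this section we assume {\bf (A2)}. Let $u$ be a finite energy solution with $\delta=\|u(0)-Q\|_{L^2}$ small. As long as $u(t)$ stays $L^2$-close to the translates of $Q$, the implicit function theorem gives a unique decomposition
\begin{equation}
\label{Decomposition}
u(t,x+\rho(t))=Q_{c(t)}(x)+\eta(t,x)\, ,\qquad\langle\eta,Q_c\rangle=0\, ,\quad\langle\eta,\nabla Q_c\rangle=0\, ,
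\end{equation}
with $\eta$ and $c-1$ small. The parameters $c$ and $\rho$ depend continuously on $u(t)\in L^2$ and are locally Lipschitz in $t$. Also $\|\eta(0)\|_{L^2}+|c(0)-1|\lesssim\delta$.

We work on an interval $[0,T]$ on which
\begin{equation}
\label{Bootstrap}
\|\eta(t)\|_{L^2}+|c(t)-1|\le\delta_1\, .
\end{equation}
Throughout this section, $\eps$ denotes quantities that depend only on $\delta_1$ and tend to $0$ with $\delta_1$. We measure the perturbation near the wave by
$$
N_0(t)=\|\sech(ax_1)\eta(t)\|_{L^2}\, ,\qquad N(t)=\|\sech(ax_1)\eta(t)\|_{H^1}\, .
$$

\medskip
\noindent
Let $\mu=\dot\rho-ce_1$ and $g=f(Q_c+\eta)-f(Q_c)=V_c\eta+R$. Then
\begin{equation}
\label{EtaEq}
\partial_t\eta=-\partial_1(\Delta\eta+g)+\dot\rho\cdot\nabla\eta+\mu\cdot\nabla Q_c-\dot c\,\Lambda Q_c\, .
\end{equation}
We have $|R|\lesssim Q_c^{p-2}\eta^2$ where $|\eta|\le Q_c/2$, and $|R|\lesssim|\eta|^p$ elsewhere. Consequently, for every $\vartheta>0$,
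\begin{equation}
\label{Remainder}
|R|\le\vartheta|\eta|+C_\vartheta|\eta|^p\, ,\qquad|R\,\nabla Q_c|\lesssim e^{-\kappa|x|}\left(\eta^2+|\eta|^{p+1}\right)\, .
\end{equation}

\begin{proposition}
\label{propPhase}
If $\delta_1$ is small, then $|\mu|+|\dot c|\lesssim N$ and $|\dot c|\lesssim N^2$ a.e.\ on $[0,T]$.
\end{proposition}

\begin{proof}
Let $L_c=-\Delta+c-V_c$. We differentiate the orthogonality conditions in \eqref{Decomposition} and use $L_c\partial_1Q_c=0$. This gives the differential equations
$$
\begin{aligned}
\dot c\,\langle Q_c-\eta,\Lambda Q_c\rangle&=\langle R,\partial_1Q_c\rangle\, ,\\
\langle\mu\cdot\nabla(Q_c+\eta),\partial_jQ_c\rangle&=\langle L_c\eta-R,\partial_1\partial_jQ_c\rangle-\dot c\,\langle\eta,\partial_j\Lambda Q_c\rangle\, .
\end{aligned}
$$
For small $\delta_1$ the coefficients on the left are uniformly invertible. By \eqref{Sobolev},
$$
\int e^{-\kappa|x|}\left(|\eta|+|\eta|^p\right)dx\lesssim N\, ,\qquad\int e^{-\kappa|x|}\left(\eta^2+|\eta|^{p+1}\right)dx\lesssim N^2\, .
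$$
The two assertions follow from the two bounds in \eqref{Remainder}.
\end{proof}

\noindent
Next we estimate the mass of $\eta$ in moving half spaces. Let $n$ be a unit vector, $0<b\le1$, and let $\ell(t)$ be Lipschitz. With $\Psi(s)=1+\tanh(bs)$ put
$$
\psi=\Psi(n\cdot x-\ell)\, ,\qquad\psi'=\Psi'(n\cdot x-\ell)\, ,
$$
$$
D=\int\psi'\left(|\nabla\eta|^2+\eta^2\right)dx\, ,\qquad m=\sup_x\psi\,e^{-\kappa|x|/2}\le2\, .
$$

\begin{lemma}
\label{lemKato}
If $n_1\ge\frac12$, then a.e.\ on $[0,T]$
$$
\begin{aligned}
\frac d{dt}\int\psi\eta^2+(2n_1-1)\int\psi'|\nabla\eta|^2&+\left(n\cdot\dot\rho+\dot\ell-4b^2\right)\int\psi'\eta^2\\
&\le\eps D+CmNN_0+\eps N^2\, .
\end{aligned}
$$
\end{lemma}

\begin{proof}
Let $G=\int_0^\eta\left(f(Q_c+s)-f(Q_c)\right)ds$, so that $\partial_1G=g\,\partial_1\eta+R\,\partial_1Q_c$. From \eqref{EtaEq} we obtain
$$
\begin{aligned}
\frac d{dt}\int\psi\eta^2={}&-\int\psi'\left(n_1|\nabla\eta|^2+2\,\partial_1\eta\;n\cdot\nabla\eta\right)+n_1\int\Psi'''(n\cdot x-\ell)\,\eta^2\\
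&-(n\cdot\dot\rho+\dot\ell)\int\psi'\eta^2+2n_1\int\psi'(\eta g-G)\\
&-2\int\psi R\,\partial_1Q_c+2\int\psi\eta\left(\mu\cdot\nabla Q_c-\dot c\,\Lambda Q_c\right)\, .
\end{aligned}
$$
The calculation is justified by mollification in $x$, because $\eta\in L^\infty(0,T;H^1)$ and $g\in L^\infty(0,T;L^2)$.

For the linear terms we use $|\Psi'''|\le4b^2\Psi'$ and $2v_1\,n\cdot v\ge-(1-n_1)|v|^2$ for $v\in\R^d$. Next,
$$
|\eta g|+|G|\lesssim e^{-\kappa|x|}\eta^2+|\eta|^{p+1}\, .
$$
Inequality \eqref{Sobolev} with $\varphi_1=\varphi_2=\sqrt{\psi'}\,\eta$ gives $\int\psi'|\eta|^{p+1}\le\eps D$. In all remaining terms we use $\psi'\le2\psi$ and $\psi e^{-\kappa|x|}\le me^{-4a|x|}$. By \eqref{Remainder}, \eqref{Sobolev} and Proposition \ref{propPhase}, these terms are bounded by $Cm(N_0^2+\eps N^2+NN_0)$.
\end{proof}

\noindent
We can now prove the main result.

\begin{theorem}
\label{thMain}
Let $d\ge2$, $1<p<1+\frac4d$ and $0<\beta\le\frac14$. There exist $\delta_0>0$ and $C$ with the following property. Every finite energy solution of \eqref{ZK} with
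$$
\delta=\|u(0)-Q\|_{L^2}\le\delta_0
$$
has the decomposition \eqref{Decomposition} for all $t\ge0$, and:
\begin{itemize}
\item[(i)] $\sup_{t\ge0}\left(\|\eta(t)\|_{L^2}+|c(t)-1|\right)\le C\delta$ and $\int_0^\infty N^2\,dt\le C\delta^2$.
\item[(ii)] There is $c_+>0$ such that $c(t)\to c_+$ and $\rho(t)/t\to c_+e_1$ as $t\to\infty$.
\item[(iii)] For every unit vector $n$ with $n_1\ge\frac12+\beta$, in particular for $n=e_1$,
$$
\lim_{t\to\infty}\big\|u(t)-Q_{c_+}(\cdot-\rho(t))\big\|_{L^2(\{n\cdot x\ge\beta t\})}=0\, .
$$
\end{itemize}
\end{theorem}

\begin{proof}
Let \eqref{Bootstrap} hold on $[0,T]$ and put $I=\int_0^TN^2\,dt<\infty$. We show that $I\lesssim\delta^2$, uniformly in $T$.

\medskip
\noindent
{\bf Step 1.} Apply Lemma \ref{lemKato} with $n=e_1$, a constant $\ell\ge0$ and $b\in\{a,2a\}$. Then $n\cdot\dot\rho=c+\mu_1$, and
$$
|\mu_1|\int\psi'\eta^2\lesssim\delta_1ND^{1/2}\le\eps(N^2+D)\, .
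$$
Hence
$$
\frac d{dt}\int\psi\eta^2+\frac14D\le CmNN_0+\eps N^2\, .
$$
For $b=a$ and $\ell=0$ we have $N^2\lesssim D$. Integrating in time gives
\begin{equation}
\label{Est1}
I\lesssim\delta^2+\int_0^TN_0^2\,dt\, .
\end{equation}
For $b=2a$ we have $\psi\le2e^{4a(x_1-\ell)}$. Since $4a=\kappa/2$, this implies $m\le2e^{-4a\ell}$. Therefore
\begin{equation}
\label{Est2}
\int_0^T\int_{|x_1-\ell|\le1}\eta^2\,dx\,dt\lesssim\delta^2+\left(e^{-4a\ell}+\eps\right)I\qquad\forall\,\ell\ge0\, .
\end{equation}

\medskip
\noindent
{\bf Step 2.} Fix a smooth $\chi_0:\R\to[0,1]$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$. For $A\ge2$ let $\chi=\chi_0(x_1-A)$ and $z=\chi\eta\in C([0,T];L^2_a)$. The implicit constants below do not depend on $A$. With
$$
r=(c-1)\eta-(V_c-V)\eta-R\, ,
$$
equation \eqref{EtaEq} gives $\partial_tz=\cA z+H+\nu$, where $\nu=\mu\cdot\nabla Q-\dot c\,\Lambda Q\in\cN$ and
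$$
H=[\chi,\partial_1L]\eta+\chi\,\partial_1r+\chi\,\mu\cdot\nabla\eta+\mu\cdot(\chi\nabla Q_c-\nabla Q)-\dot c\,(\chi\Lambda Q_c-\Lambda Q)\, .
$$
We estimate these terms in $H^{-2}_a$.

The commutator is a second order operator with coefficients supported in $|x_1-A|\le1$. It contributes at most $Ce^{aA}\|\eta\|_{L^2(\{|x_1-A|\le1\})}$. By \eqref{Remainder} and \eqref{Sobolev},
$$
\|\chi r\|_{H^{-1}_a}+\|(\partial_1\chi)r\|_{H^{-1}_a}\le\eps e^{2aA}N\, ,
$$
which bounds the second term. The third term is at most $Ce^{aA}|\mu|\,\|\eta\|_{L^2}\le\eps e^{aA}N$. By Proposition \ref{propPhase} and the decay of $Q$, the last two terms are at most $C(e^{-aA}+\eps)N$. In the same way, the orthogonality conditions give
$$
|\langle z,Q\rangle|+|\langle z,\nabla Q\rangle|=|\langle\eta,\chi Q-Q_c\rangle|+|\langle\eta,\chi\nabla Q-\nabla Q_c\rangle|\lesssim(e^{-aA}+\eps)N\, .
$$
Since $\|z(0)\|_{L^2_a}\lesssim e^{aA}\delta$, Theorem \ref{thLinear} and \eqref{Est2} with $\ell=A$ yield
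$$
\int_0^T\|z\|^2_{L^2_a}\,dt\lesssim e^{2aA}\delta^2+\left(e^{-2aA}+\eps e^{4aA}\right)I\, .
$$
Summing \eqref{Est2} over $\ell=A,A+1,\dots$ with the weights $e^{-2a\ell}$, we also get
$$
\int_0^T\|\sech(ax_1)(1-\chi)\eta\|^2_{L^2}\,dt\lesssim e^{-2aA}(\delta^2+I)\, .
$$
These two bounds control $\int_0^TN_0^2\,dt$. By \eqref{Est1},
$$
I\lesssim e^{2aA}\delta^2+\left(e^{-2aA}+\eps e^{4aA}\right)I\, .
$$
We fix first $A$ large and then $\delta_1$ small, and obtain $I\lesssim\delta^2$.

\medskip
\noindent
{\bf Step 3.} Proposition \ref{propPhase} now gives $|c(t)-c(0)|\lesssim\delta^2$ on $[0,T]$. The conserved mass equals $\|Q_c\|_{L^2}^2+\|\eta\|_{L^2}^2$, so $\|\eta(t)\|^2_{L^2}\lesssim\delta^2$ as well. For small $\delta_0$ this strictly improves \eqref{Bootstrap}. By continuity $T$ can be taken arbitrarily large, and (i) follows. Since $\dot c\in L^1(0,\infty)$ and $\mu\in L^2(0,\infty)$, we also have (ii).

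\medskip
\noindent
{\bf Step 4.} Let $0\le t_0<t_1$. We apply Lemma \ref{lemKato} with $b^2=\beta/32$ and
$$
\ell(t)=-n\cdot\rho(t)+\tfrac\beta2(t+t_1)\, .
$$
Then $2n_1-1\ge2\beta$ and $n\cdot\dot\rho+\dot\ell-4b^2=3\beta/8$. By (i) we may take $\delta_1=C\delta_0$. If $\delta_0$ is small in terms of $\beta$, the term $\eps D$ is absorbed, and $\frac d{dt}\int\psi\eta^2\le CN^2$. Thus
\begin{equation}
\label{Est3}
\int_{n\cdot(x+\rho(t_1))\ge\beta t_1}\eta(t_1)^2\,dx\le\int\psi(t_0)\,\eta(t_0)^2\,dx+C\int_{t_0}^{t_1}N^2\,dt\, .
\end{equation}
For fixed $t_0$, the weight $\psi(t_0)$ tends to $0$ pointwise as $t_1\to\infty$. So the limit superior of the left hand side is at most $C\int_{t_0}^\infty N^2\,dt$. Letting $t_0\to\infty$ and using (ii) proves (iii).
\end{proof}

\noindent
For $p=2$ one usually takes $f(u)=u^2$. All of the above applies to this nonlinearity without change, since $Q>0$ and $R=\eta^2$. With this choice \eqref{ZK} is globally well posed in $L^2$ and in $H^1$, with continuous dependence on the data, for $d=2$ \cite{Ki} and for $d=3$ \cite{HK}.

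\begin{corollary}
\label{corMain}
Let $f(u)=u^2$ and $d\in\{2,3\}$. Then Theorem \ref{thMain} holds for the solution with any initial value $u(0)\in L^2$ such that $\|u(0)-Q\|_{L^2}<\delta_0$.
\end{corollary}

\begin{proof}
Approximate $u(0)$ in $L^2$ by data in $H^1$. The corresponding solutions converge in $C([0,T];L^2)$ for every $T$, and so do their decompositions \eqref{Decomposition}. Assertion (i) passes to the limit by lower semicontinuity, and so does the bound
$$
\Big|\rho(t)-\rho(0)-e_1\int_0^tc\,ds\Big|\lesssim\delta\sqrt t\, .
$$
Along a subsequence, the measures $N^2dt$ of the approximations converge vaguely to a finite measure $\varpi$ on $[0,\infty)$. In the limit, $|c(t_1)-c(t_0)|\lesssim\varpi([t_0,t_1])$, and \eqref{Est3} holds with $\varpi([t_0,t_1])$ in place of the last integral. Now (ii) and (iii) follow as before.
\end{proof}

\section{Proof of Lemma \ref{lem:none}\ref{lemGeometry} and Theorem \ref{thRigidity}}
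\label{secRigidity}

\subsection{Proof of Lemma \ref{lemGeometry}}

Clearly $\zeta_1\ne0$ on $\Sigma$. We have
$$
\nabla P=(1+\zeta^2)e_1+2\zeta_1\zeta\, .
$$
If this vanished at a point of $\Sigma$, then $\zeta_\perp=0$ and $1+3\zeta_1^2=0$, and $P=2\zeta_1/3$ would not be real. So $\Sigma$ is a complex manifold.

\medskip
\noindent
{\bf Proof of (i).} Let $\Gamma$ be a component of $\Sigma\cap T(B_r)$, and let $\zeta^k=\xi^k+iy^k$ be a minimizing sequence for $|y|$ on $\Gamma$. We may assume that $|y^k|\le r'<r$.

Suppose first that $|\xi^k|\to\infty$. Then $\zeta_1^k=\omega/(1+(\zeta^k)^2)\to0$, and $|\xi^k_\perp|\to\infty$. Choose $\eps>0$ with $r'^2+\eps^2<r^2$. For large $k$ and all $t\in[0,1]$, the map
$$
\zeta_1\mapsto\frac{\omega}{1+\zeta_1^2+(\xi^k_\perp+ity^k_\perp)^2}
$$
is a contraction of the disc $|\zeta_1|\le\eps$. Its fixed point is continuous in $t$, equals $\zeta^k_1$ for $t=1$, and is real for $t=0$. This gives a path in $\Sigma\cap T(B_r)$ from $\zeta^k$ to a real point.

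Otherwise the minimum is attained at some $\zeta=\xi+iy\in\Gamma$. Suppose that $y\ne0$. Then $y\cdot\im v=0$ for all tangent vectors $v$ of $\Sigma$ at $\zeta$. The tangent space is a complex subspace, so $y\cdot v=0$ for all these $v$. Hence $\nabla P(\zeta)$ is a complex multiple of $y$. We claim that
\begin{equation}
\label{Critical}
\re(1+\zeta^2)\le0\, .
\end{equation}

If $y_\perp=0$, then $\zeta_\perp=0$, and $\zeta_1$ is a nonreal root of $t^3+t=\omega$. The real root has the sign of $\omega$, and the three roots add up to $0$. So $\re(1+\zeta^2)=\re(\omega/\zeta_1)<0$.

If $y_\perp\ne0$, the real vector $n=(|y_\perp|^2,-y_1y_\perp)$ is orthogonal to $y$. Therefore
$$
0=n\cdot\nabla P=|y_\perp|^2(1+\zeta^2)+2\zeta_1\,n\cdot\xi\, .
$$
Thus $1+\zeta^2$ is a real multiple of $\zeta_1$. As their product $\omega$ is real and nonzero, $\zeta_1$ is either purely imaginary or real. In the first case $\re(1+\zeta^2)=0$. In the second case $y_1=0$ and $1+\zeta^2=-2\xi_1^2$. This proves \eqref{Critical}.

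Inequality \eqref{Critical} says that $1+|\xi|^2\le|y|^2$, and $|y|<r_0$. Hence
$$
|\omega|=|\zeta_1||1+\zeta^2|\le\sqrt2\,r_0\Big(r_0^2-1+2r_0\sqrt{r_0^2-1}\Big)\, .
$$
This is false if $r_0>1$ is close enough to $1$. So $y=0$.

\medskip
\noindent
{\bf Proof of (ii).} A point with $\im\zeta=\tau e_+$ can be written as
\begin{equation}
\label{Coordinates}
\zeta=\sigma e_++se_-+(0,0,\xi'')\, ,\qquad\sigma=t+i\tau\, ,\quad s,t\in\R\, ,\quad\xi''\in\R^{d-2}\, .
\end{equation}
Then $2\zeta_1=\sigma+s$. With $M=1+|\xi''|^2$ we have
\begin{equation}
\label{Cubic}
\begin{aligned}
q(\sigma):=2(P-\omega)&=(\sigma+s)(M+\sigma^2-\sigma s+s^2)-2\omega\\
&=\sigma^3+M\sigma+s^3+Ms-2\omega\, .
\end{aligned}
\end{equation}
In particular $\im q=\tau(3t^2+M-\tau^2)$. For $\tau>0$ the equation $\im q=0$ therefore reads
$$
\tau^2=1+|\xi''|^2+3t^2\, .
$$
The equation $\re q=0$ then determines $s$ as a continuous function of $(t,\xi'')$, because $s\mapsto s^3+Ms$ is an increasing bijection of $\R$. If $\tau>1$, then $(t,\xi'')\ne0$. Multiplying $(t,\xi'')$ by factors that increase to $1$ produces the required points.

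\medskip
\noindent
{\bf Proof of (iii).} In the coordinates \eqref{Coordinates}, $2e_+\cdot\nabla P=q'(\sigma)=3\sigma^2+M$. We have
$$
\im q'=6t\tau\, ,\qquad\tau^{-1}\im q-\re q'=2\tau^2\, .
$$
Hence $\tau|\sigma|\lesssim|q|+|q'|$ for $\tau\ge1$, which proves (iii) when $|s|\le3|\sigma|$.

If $|s|\ge3|\sigma|$, then $|\sigma+s|\ge2\tau$ and
$$
\re(M+\sigma^2-\sigma s+s^2)\ge s^2/2\ge\tau^2\, .
$$
By \eqref{Cubic}, $|q|\ge\tau^2|\sigma+s|-2|\omega|\ge\tau^2|\zeta_1|$ for large $\tau$. \qed

\subsection{Proof of Theorem \ref{thRigidity}}

Let $F=Vz$ and
$$
\cY=\{y\in\R^d\mid e^{y\cdot x}z\in L^2\}\, .
$$
This set is convex and contains $ae_1$. We have $e^{y\cdot x}F\in L^2$ for all $y$ in the open convex set $\cY+B_\kappa$, so $\hat F$ is holomorphic on $T(\cY+B_\kappa)$. For every $y\in\cY$, the equation for $z$ gives
\begin{equation}
\label{FourierEq}
(P-\omega)\hat z=\zeta_1\hat F\qquad\text{a.e.\ on }\{\im\zeta=y\}\, .
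\end{equation}
Since $\hat z$ is holomorphic on $T({\rm int}\,\cY)$, it follows that
\begin{equation}
\label{Vanishing}
\hat F=0\qquad\text{on }\Sigma\cap T({\rm int}\,\cY)\, .
\end{equation}
The first lemma is a converse.

\begin{lemma}
\label{lemExtension}
Let $\Omega\subset\cY+B_\kappa$ be an open ball that meets $\cY$. If $\hat F=0$ on $\Sigma\cap T(\Omega)$, then $\Omega\subset\cY$.
\end{lemma}

\begin{proof}
Since $\nabla P\ne0$ on $\Sigma$, the function $h=\hat F/(P-\omega)$ is holomorphic on $T(\Omega)$. For fixed $\zeta_\perp$, $P-\omega$ is a monic cubic in $\zeta_1$ with second derivative $6\zeta_1$. We apply Proposition \ref{propDivision} with $k=2$ for almost every $\xi_\perp$ and integrate in $\xi_\perp$. For $y\in\Omega$ and small $\eps$ this gives
$$
\|\zeta_1h\|_{L^2(\{\im\zeta=y\})}\le C_\eps\sum_\pm\big\|e^{(y\pm\eps e_1)\cdot x}F\big\|_{L^2}\, .
$$
The right hand side is locally bounded in $y$. By the Paley--Wiener theorem for tubes \cite[Chapter III]{SW}, $\zeta_1h$ is the transform of a function $z'$ with $e^{y\cdot x}z'\in L^2$ for all $y\in\Omega$. Using \eqref{FourierEq} at a point of $\Omega\cap\cY$, we find $z'=z$.
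\end{proof}

\begin{lemma}
\label{lemReal}
$\hat F=0$ on $\Sigma\cap\R^d$.
\end{lemma}

\begin{proof}
If $a=0$, this follows from \eqref{FourierEq}, since otherwise $\hat z$ would not be locally square integrable. Let $a>0$ and
$$
\Phi(\zeta)=\frac{\zeta_1\hat F(\zeta)\overline{\hat F(\bar\zeta)}}{P(\zeta)-\omega}\, .
$$
The numerator is holomorphic near $\{\im\zeta=te_1,\ |t|\le a\}$, because $2a<\kappa$. By Plancherel's theorem and \eqref{FourierEq},
$$
(2\pi)^d\int V|z|^2\,dx=\int\Phi(\xi+iae_1)\,d\xi\, .
$$
The left hand side is real and $\Phi(\bar\zeta)=\overline{\Phi(\zeta)}$. So the integrals of $\Phi$ over $\im\zeta=ae_1$ and $\im\zeta=-ae_1$ are equal.

For real $\xi_\perp$, \eqref{ImP} shows that $P-\omega$ has exactly one zero in the strip $|\im\zeta_1|\le a$. This zero is real and simple, and it has the sign of $\omega$. The residue theorem in $\zeta_1$ gives
$$
\int\frac{\xi_1|\hat F(\xi)|^2}{\partial_1P(\xi)}\bigg|_{P(\xi)=\omega}d\xi_\perp=0\, .
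$$
Since $\partial_1P>0$ on $\R^d$, the integrand has a fixed sign and must vanish.
\end{proof}

\noindent
We now complete the proof in three steps.

\medskip
\noindent
{\bf Step 1: $B_{r_0}\subset\cY$.} Suppose that $a<r\le r_0$ and $B_r\subset\cY+B_\kappa$. Near each of its real points, $\Sigma$ is the graph of a holomorphic function of $\zeta_\perp$ that is real for real $\zeta_\perp$. By Lemma \ref{lemReal}, $\hat F$ vanishes on $\Sigma$ near these points. Lemma \ref{lemGeometry} (i) and the identity theorem show that $\hat F=0$ on $\Sigma\cap T(B_r)$. Lemma \ref{lemExtension} gives $B_r\subset\cY$, and hence $B_{r+\kappa}\subset\cY+B_\kappa$. We can start with $r=\min\{\kappa-a,r_0\}$, and we reach $r_0$ after finitely many repetitions.

\medskip
\noindent
{\bf Step 2: $\tau e_+\in{\rm int}\,\cY$ for all $\tau\ge0$.} Let $\tau_\ast=\sup\{\tau\mid\tau e_+\in\cY\}$. By Step 1, $\tau_\ast>1$. By convexity, $\tau e_+\in{\rm int}\,\cY$ for $0\le\tau<\tau_\ast$.

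Suppose that $\tau_\ast<\infty$. Then $\tau_\ast e_+\in\cY+B_\kappa$. By Lemma \ref{lemGeometry} (ii), every point of $\Sigma$ with imaginary part $\tau_\ast e_+$ lies in the closure of $\Sigma\cap T({\rm int}\,\cY)$, which is an open subset of $\Sigma$. By \eqref{Vanishing} and the identity theorem, $\hat F$ vanishes on $\Sigma$ near every such point.

Let $\Omega$ be a small ball about $\tau_\ast e_+$. On $\Sigma\cap T(\Omega)$ we have $|\zeta_1|\ge\tau_\ast/4$. So $1+\zeta^2=\omega/\zeta_1$ is bounded there, and hence so is $\zeta$. By compactness, $\hat F=0$ on $\Sigma\cap T(\Omega)$ once $\Omega$ is small enough. Lemma \ref{lemExtension} then gives $\Omega\subset\cY$, which contradicts the definition of $\tau_\ast$.

\medskip
\noindent
{\bf Step 3: $z=0$.} Let $\eps=\min\{\kappa/2,1\}$ and let $\tau$ be large. By Step 2 and \eqref{Vanishing}, $h=\hat F/(P-\omega)$ is holomorphic near all points with $\im\zeta=\tau'e_+$, $|\tau'-\tau|\le\eps$. We apply Proposition \ref{propDivision} with $k=0,1$ to the cubic \eqref{Cubic} in the variable $\sigma$, and integrate in $(s,\xi'')$. Since $\hat z=\zeta_1h$, Lemma \ref{lemGeometry} (iii) gives
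$$
\tau\big\|e^{\tau e_+\cdot x}z\big\|_{L^2}\le C\sum_\pm\big\|e^{(\tau\pm\eps)e_+\cdot x}Vz\big\|_{L^2}\le C'\big\|e^{\tau e_+\cdot x}z\big\|_{L^2}\, .
$$
The norm on the right is finite, and $C'$ does not depend on $\tau$. Taking $\tau>C'$ shows that $z=0$. \qed

\section{Proof of Proposition \ref{propDivision}}
\label{secHardy}

\noindent
Write $q(\sigma)=\prod_{j=1}^3(\sigma-r_j)$ and $b_j=\tau-\im r_j$. Three intervals of length $\eps/8$ cannot cover $[\eps/2,\eps)$. We can therefore choose $\eps'\in[\eps/2,\eps)$ with
$$
\big||b_j|-\eps'\big|\ge\eps/16\, ,\qquad j=1,2,3\, .
$$
Let $W(s)=e^{\tau s}\cosh(\eps's)$ and $D=-i\,d/ds$. We claim that
\begin{equation}
\label{FirstOrder}
\|W\varphi\|_{L^2}\le\frac{16}\eps\,\|W(D-r_j)\varphi\|_{L^2}\qquad\text{whenever }W\varphi,\ W\varphi'\in L^2\, .
\end{equation}
To see this, divide $\varphi$ by the solution of the homogeneous equation, that is, write $\varphi=e^{ir_js}v$. Then
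$$
W|\varphi|=w|v|\, ,\qquad W|(D-r_j)\varphi|=w|v'|\, ,\qquad w=e^{b_js}\cosh(\eps's)\, .
$$
The logarithmic derivative $\theta=b_j+\eps'\tanh(\eps's)$ of $w$ satisfies
$$
\theta'+\theta^2=b_j^2+\eps'^2+2b_j\eps'\tanh(\eps's)\ge\left(|b_j|-\eps'\right)^2\ge(\eps/16)^2\, .
$$
So \eqref{FirstOrder} follows from Proposition \ref{propHardy} below.

\medskip
\noindent
The function $h$ is bounded on compact parts of the strip, and $|\sigma|^3|h|\le2|\hat F|$ for large $|\sigma|$. Hence $\|(1+|\sigma|)^3h\|_t$ is bounded for $|t-\tau|\le\eps$. By the Paley--Wiener theorem, $h=\hat\varphi$ with $W\varphi^{(k)}\in L^2$ for $k\le3$, and $q(D)\varphi=F$.

The polynomial $q^{(k)}$ is a sum of at most six products of $3-k$ distinct factors $\sigma-r_j$. We apply \eqref{FirstOrder} $k$ times to each product, inserting the missing factors one by one. This gives
$$
\|e^{\tau s}q^{(k)}(D)\varphi\|_{L^2}\le\|Wq^{(k)}(D)\varphi\|_{L^2}\le6\Big(\frac{16}\eps\Big)^k\|e^{\tau s}\cosh(\eps s)F\|_{L^2}\, .
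$$
By Plancherel's theorem this is the assertion. \qed

\medskip
\noindent
The last ingredient is the Hardy inequality. It is the counterpart, for weights that grow, of \cite[Proposition 5.5]{St}. Decay of $v$ at infinity replaces the condition imposed there that $v$ vanish at a point.

\begin{proposition}
\label{propHardy}
Let $w\in C^2(\R)$ be positive and $\theta=w'/w$. Suppose that $\theta$ and $\theta'$ are bounded and that $\theta'+\theta^2\ge\kappa_0>0$. Then
$$
\int|v|^2w^2\,ds\le\frac1{\kappa_0}\int|v'|^2w^2\,ds
$$
for every $v\in H^1_{\rm loc}(\R)$ with $wv,\,wv'\in L^2(\R)$.
\end{proposition}

\begin{proof}
The function $\phi=wv$ lies in $H^1(\R)$, and $wv'=\phi'-\theta\phi$. An integration by parts gives
$$
\int|v'|^2w^2\,ds=\int|\phi'|^2\,ds+\int(\theta^2+\theta')|\phi|^2\,ds\ge\kappa_0\int|v|^2w^2\,ds\, .\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKV}
Badreddine, R., Killip, R., Visan, M.,
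Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$,
arXiv:2606.12951, 2026.

\bibitem{dB}
de Bouard, A.,
Stability and instability of some nonlinear dispersive solitary waves in higher dimension,
Proc. Roy. Soc. Edinburgh Sect. A, Vol. 126, 89--112, 1996.

\bibitem{CGNT}
Chang, S.-M., Gustafson, S., Nakanishi, K., Tsai, T.-P.,
Spectra of linearized operators for NLS solitary waves,
SIAM J. Math. Anal., Vol. 39, 1070--1111, 2007.

\bibitem{CMPS}
C\^ote, R., Mu\~noz, C., Pilod, D., Simpson, G.,
Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons,
Arch. Ration. Mech. Anal., Vol. 220, 639--710, 2016.

\bibitem{CDM}
Cuccagna, S., Del Santo, D., Maeda, M.,
The virial--Kato method and the asymptotic stability of solitons of the generalized Benjamin, Bona and Mahony equation,
arXiv:2610.41549, 2026.

\bibitem{FHRY}
Farah, L.G., Holmer, J., Roudenko, S., Yang, K.,
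Asymptotic stability of solitary waves of the 3D quadratic Zakharov--Kuznetsov equation,
Amer. J. Math., Vol. 145, 1695--1775, 2023.

\bibitem{FHRY2}
Farah, L.G., Holmer, J., Roudenko, S., Yang, K.,
Blow-up in finite or infinite time of the 2D cubic Zakharov--Kuznetsov equation,
arXiv:1810.05121, 2018.

\bibitem{FH}
Froese, R., Herbst, I.,
Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators,
Comm. Math. Phys., Vol. 87, 429--447, 1982.

\bibitem{GH}
Gr\"unrock, A., Herr, S.,
The Fourier restriction norm method for the Zakharov--Kuznetsov equation,
Discrete Contin. Dyn. Syst., Vol. 34, 2061--2068, 2014.

\bibitem{HS}
Herbst, I., Skibsted, E.,
Decay of eigenfunctions of elliptic PDE's, I,
Adv. Math., Vol. 270, 138--180, 2015.

\bibitem{HK}
Herr, S., Kinoshita, S.,
Subcritical well-posedness results for the Zakharov--Kuznetsov equation in dimension three and higher,
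Ann. Inst. Fourier, Vol. 73, 1203--1267, 2023.

\bibitem{Ho}
H\"ormander, L.,
Lower bounds at infinity for solutions of differential equations with constant coefficients,
Israel J. Math., Vol. 16, 103--116, 1973.

\bibitem{Ka}
Kato, T.,
On the Cauchy problem for the (generalized) Korteweg--de Vries equation,
Adv. Math. Suppl. Stud., Vol. 8, 93--128, 1983.

\bibitem{Ki}
Kinoshita, S.,
Global well-posedness for the Cauchy problem of the Zakharov--Kuznetsov equation in 2D,
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, Vol. 38, 451--505, 2021.

\bibitem{Kw}
Kwong, M.K.,
Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$,
Arch. Ration. Mech. Anal., Vol. 105, 243--266, 1989.

\bibitem{Ma}
Martel, Y.,
Linear problems related to asymptotic stability of solitons of the generalized KdV equations,
SIAM J. Math. Anal., Vol. 38, 759--781, 2006.

\bibitem{MV}
Merle, F., Vega, L.,
$L^2$ stability of solitons for KdV equation,
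Int. Math. Res. Not., No. 13, 735--753, 2003.

\bibitem{PW}
Pego, R.L., Weinstein, M.I.,
Asymptotic stability of solitary waves,
Comm. Math. Phys., Vol. 164, 305--349, 1994.

\bibitem{Pr}
Pr\"uss, J.,
On the spectrum of $C_0$-semigroups,
Trans. Amer. Math. Soc., Vol. 284, 847--857, 1984.

\bibitem{St}
Stannat, W.,
Stability of travelling waves in stochastic bistable reaction-diffusion equations,
arXiv preprint, April 2014.

\bibitem{SW}
Stein, E.M., Weiss, G.,
Introduction to Fourier Analysis on Euclidean Spaces,
Princeton University Press, Princeton, 1971.

\bibitem{We}
Weinstein, M.I.,
Modulational stability of ground states of nonlinear Schr\"odinger equations,
SIAM J. Math. Anal., Vol. 16, 472--491, 1985.

\end{thebibliography}
\end{document}
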